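\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{rk}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{clly}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand{\re}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cl}{\operatorname{Cl}}
\newcommand{\cri}{\operatorname{Crit}}
\newcommand{\CR}{\operatorname{CR}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\XX}{\mathcal{X}^{1,\omega}(M)}
\newcommand{\G}{\mathcal{G}}
\newcommand{\la}{\lambda}

\title{Homoclinic classes for generic vector fields\\ beyond the $C^1$ topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study vector fields on a closed manifold whose derivative has modulus of
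continuity $\omega(r)=(\log 1/r)^{-\beta}$, for any $\beta<1$, with the
corresponding topology. For a residual set of them, each homoclinic class is a
chain recurrence class, and the periodic orbits and singularities are dense in the
chain recurrent set. In particular the homoclinic classes are maximal transitive
and saturated, and they form no cycles. This carries the theorem of Carballo,
Morales and Pacifico, and its strengthening by Bonatti and Crovisier, to
topologies strictly finer than $C^1$.
\end{abstract}

\section{Introduction}

We prove that the basic properties of homoclinic classes of generic $C^1$ flows
survive when the perturbations must also be small for a logarithmic modulus of
continuity of the derivative.

Carballo, Morales and Pacifico \cite{CMP} showed that the homoclinic classes of a
$C^1$ generic vector field have the seven properties listed in
Corollary~\ref{cor} below. Their proof rests on Pugh's general density theorem
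\cite{Pu} and on Hayashi's connecting lemma \cite{Ha,Ar,WX}. Bonatti and Crovisier
\cite{BC} then connected pseudo-orbits and identified generic homoclinic classes
with chain recurrence classes (see \cite{GY} for flows). All these results concern
the $C^1$ topology. In higher regularity even the closing lemma is open
\cite[Question 2.11]{Cr}. It is known for special classes of systems, as in
\cite{AI,GS}, and there are obstructions to local perturbation \cite{Gu}. We know
of no earlier result of this kind, for arbitrary vector fields, that controls an
explicit modulus of continuity of the derivative.

Let $M$ be a closed manifold of dimension $n\ge2$. Throughout,
$\omega:(0,\infty)\to(0,\infty)$ is concave and nondecreasing, and for some $c>0$
\begin{equation}\label{mod}
\omega(r)\ \ge\ c\,\frac{(\log\log (1/r))^{11}}{\log (1/r)}
\qquad\text{for all small }r .
\end{equation}
For example, $\omega(r)$ may equal $(\log 1/r)^{-\beta}$ near $0$, with
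$0<\beta<1$. In a fixed finite atlas put
\[
\|Y\|_\omega=\|Y\|_{C^1}+\sup_{x\ne y}\frac{|DY(x)-DY(y)|}{\omega(|x-y|)} .
\]
Let $\XX$ be the closure of the $C^\infty$ vector fields for this norm. It is a
separable Banach space. If $\omega\equiv1$ it is the space of all $C^1$ fields.
If $\omega(0^+)=0$ it is meagre in that space, so $C^1$ genericity says nothing
about it.

We write $X_t$ for the flow of $X$, $\Omega(X)$ for its nonwandering set, and
$\cri(X)$ for the union of its \emph{critical orbits}, that is, periodic orbits
and singularities. The homoclinic class $H_X(p)$ of a hyperbolic periodic orbit
$p$ is the closure of the transverse intersections of $W^s_X(p)$ and $W^u_X(p)$,
including $p$ itself. It is transitive.

An \emph{$\varepsilon$-curve} is a continuous, piecewise $C^1$ curve $x(t)$ with
$|\dot x-X(x)|\le\varepsilon$. We write $x\dashv y$ if for each $\varepsilon>0$
an $\varepsilon$-curve of duration at least $1$ goes from $x$ to $y$. This is the
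usual chain relation. It is transitive, and closed in $(X,x,y)$. The chain
recurrent set $\CR(X)=\{x:x\dashv x\}$ splits into chain recurrence classes, which
are compact, connected and invariant. The class of $p$ is denoted $C_X(p)$.

Let $\Lambda$ be compact and invariant, and let $W^s(\Lambda)$, $W^u(\Lambda)$ be
the sets of points asymptotic to it in the future and in the past. We call
$\Lambda$ \emph{saturated} if $W^s(\Lambda)\cap W^u(\Lambda)=\Lambda$,
\emph{isolated} if it is the maximal invariant set of a neighborhood, and
\emph{$\Omega$-isolated} if $\Omega(X)\setminus\Lambda$ is closed. It is
\emph{Lyapunov stable} if it has arbitrarily small forward invariant
neighborhoods. A transitive set is \emph{maximal transitive} if it contains each
transitive set that it meets. Disjoint sets $\Lambda_i$, $i\in\mathbb Z/k$, form
a \emph{cycle} if $W^u(\Lambda_i)\setminus\Lambda_i$ meets
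$W^s(\Lambda_{i+1})\setminus\Lambda_{i+1}$ for all $i$.

\begin{maintheorem}\label{thA}
Let $\omega$ satisfy \eqref{mod}. For every $X$ in a residual subset of $\XX$, all
critical orbits are hyperbolic and:
\begin{enumerate}
\item $H_X(p)=C_X(p)$ for each periodic orbit $p$.
\item $\cl(\cri(X))=\Omega(X)=\CR(X)$.
\item For each critical orbit $O$, the set $\cl(W^u_X(O))$ equals
$\{y:O\dashv y\}$ and is Lyapunov stable. The same holds for $-X$.
\end{enumerate}
\end{maintheorem}

\begin{clly}\label{cor}
For $X$ in the same residual subset:
\begin{enumerate}
\item Homoclinic classes are maximal transitive, so two of them are equal or
disjoint.
\item Homoclinic classes are saturated.
\item $H_X(p)$ is an upper semicontinuous function of the periodic point $p$.
\item For homoclinic classes, being isolated and being $\Omega$-isolated are
equivalent.
\item A hyperbolic homoclinic class is isolated.
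\item Homoclinic classes form no cycle.
\item The number of homoclinic classes is finite exactly when each of them is
isolated and their union is closed.
\end{enumerate}
\end{clly}

The case $\omega\equiv1$ of the corollary is the main theorem of \cite{CMP}.

The proof keeps the scheme of \cite{BC}: jumps are collected in disjoint towers,
and removed after two rounds of shortcuts. We make this scheme quantitative. A
tower of height $N$ and width $\exp(-N^{1+o(1)})$ allows perturbations of $C^1$
size $O(1/N)$. For this we replace Pugh's linear algebra by the isotropic position
of Tyler, Barthe and Forster \cite{Ty,Ba,Fo}. We control almost periodic points by
a quantitative Kupka--Smale lemma, in the spirit of \cite{Yo,KH}, proved with the
Lov\'asz local lemma \cite{EL}. The towers come from a marker construction with
general position, as in \cite{BC,Li}. These tools are in Section~\ref{s-pl}, with
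two proofs left to the Appendix.

They give items 2 and 3 of Theorem~\ref{thA}, but not item 1. Hayashi's lemma,
which \cite{CMP} uses at that point, perturbs at uncontrolled scales. In
Section~\ref{s-hc} we replace it by an induction through many scales, in which
each step clears room for the next, coarser one. Section~\ref{s-pr} contains the
Baire arguments.

\begin{rk}
One would like Theorem~\ref{thA} in the $C^{1+\alpha}$ and $C^r$ topologies, and we
do not prove this. At scale $r$ our towers have height at most $\log(1/r)$, so the
method stops at $\omega(r)=1/\log(1/r)$. Condition \eqref{mod} reaches that modulus
up to a power of $\log\log(1/r)$. We do not claim that the theorem fails beyond it.
\end{rk}

\section{Perturbation lemmas}\label{s-pl}

In this section and the next, $X$ is a fixed smooth vector field with hyperbolic
singularities, and $m=n-1$. The constants $C,c>0$ may change from line to line.
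They never depend on the perturbations or on the parameter $T$ below.

\subsection*{Sections}

\begin{lemma}\label{l-sec}
There are $s_0>0$ and transverse discs $D_i\cong B(0,7\ell_i)\subset\re^m$, locally
finite in the regular set, with $\ell_i$ comparable to $|X|$ on $D_i$, such that:
\begin{enumerate}
\item The boxes $X_{[-s_0,0]}(D_i)$ are embedded and disjoint. They are uniformly
smooth when lengths are divided by $\ell_i$.
\item Every regular orbit meets $S_1$ in each time interval of length $1/2$.
\end{enumerate}
Here $S=\bigcup D_i$, and $S_k$ is the union of the concentric balls of radius
$k\ell_i$.
\end{lemma}

The discs extend to radius $8\ell_i$ with the same properties. We use the extension
tacitly when a nearby orbit just misses a rim. Distances in $S$ are taken inside a
disc.

Let $\G$ be the set of smooth diffeomorphisms $g$ of $S$ that equal the identity
off a compact subset of $S_6$ and satisfy $\|Dg-I\|\le\varepsilon_0$, with
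$\varepsilon_0$ small. Let $\chi$ increase from $0$ to $1$ inside $(-s_0,0)$, and
put $g_s=\id+\chi(s)(g-\id)$. In the coordinates $(s,a)\mapsto X_s(a)$ of the
boxes, replace $X=\partial_s$ by
\[
X^g=\partial_s+\chi'(s)\,(g-\id)\circ g_s^{-1}.
\]
Then $X^g$ follows $X$ and applies $g$ on each arrival at $S$. It depends
continuously on $g$ in the $C^1$ topology. Orbits of $X^g$ are called
\emph{$g$-orbits}, and their intersections with $S$ are \emph{crossings}.

Let $[g]$ be the $\omega$-seminorm of $Dg$. On $D_i$ we have
$|g-\id|/\ell_i+|Dg-I|\le C\omega(\ell_i)[g]$. The chain rule in the rescaled boxes
and the concavity of $\omega$ therefore give, for $[g]\le1$,
\begin{equation}\label{norms}
\|X^g-X\|_\omega\le C[g],\qquad [\tau\circ g]\le[g]+C[\tau].
\end{equation}
Concavity also gives
\begin{equation}\label{interp}
\|D\tau-I\|\le\varepsilon,\quad\|D^2\tau\|\le\varepsilon/b
\quad\Longrightarrow\quad[\tau]\le2\varepsilon/\omega(b).
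\end{equation}
All the maps that we build will be as close to the identity as we wish, so they
stay in $\G$.

Every regular $g$-orbit meets $S_2$ in each unit of time. It also leaves a fixed
isolating neighborhood of the singularities. So we can fix finitely many discs,
called the \emph{core}, with the following property. Every regular $g$-orbit meets
the core part of $S_2$, and does so within time $C$ of each of its core crossings.
Let $K$ be the closure of the core part of $S_4$. Fix a Lipschitz function
$\Psi:S\to[0,3]$, supported in $K$, with $\Psi\ge2$ on the core part of $S_3$.

A \emph{level} is a large number $T$, to which we attach
\[
\la=e^{-T\log^2T},\qquad N=\lfloor T/\log^4T\rfloor,\qquad
\Theta=e^{C_0T},\qquad T^+=T\log^3T .
\]
We call $T^+$ the next level, and we put $q=3m+12$. By Gronwall's inequality we can
choose $C_0\ge1$ so that the following holds along every $g$-orbit arc of duration
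at most $5T$ that meets the core.
\begin{itemize}
\item The arc has at most $CT$ crossings, all in discs with $\ell_i\ge1/\Theta$.
\item The holonomy between two crossings is defined on a ball of radius $1/\Theta$
and is $\Theta$-bi-Lipschitz. Its flight time is $\Theta$-Lipschitz, and its second
derivative is at most $\Theta(1+\|D^2g\|)$.
\item Replacing $g$ by $f$ changes the holonomy by at most $\Theta\|f-g\|_0$, and
its derivative by at most $\Theta(1+\|D^2g\|)\|f-g\|_{C^1}$.
\end{itemize}
We use these facts constantly. We also use that $\Theta^{O(\log T)}=\la^{-o(1)}$,
and that $e^{-T^+}$ is smaller than any fixed power of $\la$.

\subsection*{Almost periodic points}

A point $a\in K$ is \emph{almost periodic} if its orbit has a crossing within
$\la^2$ of $a$ at some time in $(0,T]$.

\begin{lemma}\label{l-ks}
Suppose $\|Dg-I\|\le\varepsilon_0/2$ and $\|D^2g\|\le e^T$. There is $\tau=\id+u$,
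with $u$ supported in the core, $\|u\|_{C^1}\le\Theta^{-5}$ and
$\|D^2u\|\le\la^{-o(1)}$, such that $\tau\circ g$ has a finite set $\Gamma$ of
hyperbolic periodic orbits with these properties.
\begin{enumerate}
\item The periods are at most $4T$, and the crossings of $\Gamma$ are
$\la^{o(1)}$-separated.
\item Every almost periodic point is within $\la$ of a crossing of $\Gamma$, and
$\Gamma$ contains all periodic orbits of period at most $T$.
\item If $a_0,\dots,a_l$ is an orbit of the Poincar\'e map of a crossing $o$ of
$\Gamma$ that stays within $2\la$ of $o$, then
$|a_k-o|\le e^{-\la k}+e^{-\la(l-k)}$.
\end{enumerate}
\end{lemma}

A pair $(g,E)$ is \emph{prepared} at level $T$ if $\|D^2g\|\le\la^{-1}$, the set
$E\subset S$ is compact and contains the almost periodic points, and
\begin{equation}\label{thin}
\begin{array}{c}
\text{the $\la$-neighborhood of $E$ is covered by at most $\la^{-1}$ balls}\\
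\text{whose radii have sum at most $e^{-T/2}$.}
\end{array}
\end{equation}
Lemma~\ref{l-ks} gives a prepared pair $(\tau\circ g,E)$, where $E$ is the closed
$\la$-neighborhood of the core crossings of $\Gamma$. We call it a \emph{free}
preparation. We will also need to protect a half-orbit.

\begin{lemma}\label{l-cut}
Let $g$ be as in Lemma~\ref{l-ks}. Let $P$ be a half-orbit of $g$ whose core
crossings are covered by $e^{T/4}$ balls of radius $\Theta^{-3}$. There is a
prepared pair $(\tau\circ g,E)$ such that $\|\tau-\id\|_{C^1}\le e^{-T}$,
$\|D^2\tau\|\le\la^{-o(1)}$, and $P$ is a half-orbit of $\tau\circ g$.
\end{lemma}

\begin{proof}
Multiply the $u$ of Lemma~\ref{l-ks} by a cut-off that vanishes near the core
crossings of $P$ and equals $1$ at distance $\ge\Theta^{-3}$ from them. The bounds
follow, and $P$ is preserved.

Consider the arc that makes a point $a$ almost periodic. If it never meets the
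region where $u$ was changed, then $a$ is within $\la$ of $\Gamma$. Otherwise it has
a crossing within $2\Theta^{-3}$ of a crossing of $P$. Following $P$ in the
direction in which it is infinite, we find that one end of the arc is within
$2\Theta^{-2}$ of $P$. So we can take for $E$ the union of the closed
$\la$-neighborhood of the core crossings of $\Gamma$ and the closed
$3\Theta^{-2}$-neighborhood of those of $P$.
\end{proof}

In both preparations, \eqref{interp} gives $[\tau]\le e^{-T/2}$.

\subsection*{Towers}

A \emph{column} for $g$ consists of a center $z\in K$, a radius $r$, and a time
interval $I\subset[0,T]$ of length $5N$. Its \emph{tube} is $X^g_I(B(z,10r))$.
Choose $2N+2$ crossings of the orbit of $z$ in $S_2$, at times in $I$ at distance
at least $1$ from its ends. The first $N+1$ are the \emph{floors} $0,\dots,N$ of
the \emph{lower tower}. The others are the floors $0,\dots,N$ of the
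\emph{upper tower}.

For a given tower, take $z$ as origin. Let $H_k:B(0,10r)\to S$ be the $g$-holonomy
to floor $k$, and put $A_k=DH_k(0)$. Suppose $\|f-g\|_0\le\la^{q-1}$. A \emph{pass}
of an $f$-orbit is an arc from a point $H_0(\alpha)$, $|\alpha|<6r$, to floor $N$.
We call $\alpha$ its \emph{entry}, and we call the pass \emph{deep} if
$|\alpha|<3r$. The radii will satisfy $r\ge\la^{q-2}$. So a pass stays well inside
the tube, and its orbit crossed $B(z,7r)$ at most $T$ units of time earlier.

\begin{lemma}\label{l-tow}
Let $(g,E)$ be prepared at level $T$. There is a system of at most $\la^{-C}$
columns with these properties.
\begin{enumerate}
\item The tubes are embedded and disjoint, $\la^{q-2}\le r\le\la^7$, and
$\dist(z,E)\ge\la/3$.
\item Let $\|f-g\|_0\le\la^{q-1}$, and let $a\in S$ satisfy $\Psi(a)\ge2$ and
$\dist(a,E)\ge\la$. Within time $\la^{-C}$ before or after $a$, the $f$-orbit of
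$a$ passes through both towers of some column with entries $|\alpha|<2r$. The
center of that column satisfies $\Psi(z)\ge\Psi(a)-2/T$.
\item Suppose that this lemma has been applied to $g_-$ at the previous level, and
that $\|g-g_-\|_0\le\la_-^{q-1}$. Then the new tubes can be taken disjoint from the
previous ones.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{A height function.} Put $\rho=\la^{2m+1}$ and
$\varphi_0=\Psi\cdot\min(1,\dist(\cdot,E)/\la)$. Take a partition of unity
$(\chi_i)$ on $K$, of bounded multiplicity, with supports of diameter less than
$\la^2$, with $\sum\chi_i\le1$ on $S$, and with Lipschitz constants $C\la^{-2}$.
Let $\varphi=\varphi_0+\sum x_i\chi_i$, where the $x_i$ are independent and uniform
in $[0,1/T]$.

On an arc of duration $T$, the crossings with $\varphi_0>0$ are more than $\la^2$
apart. So the values of $\varphi$ there are independent, with densities at most
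$CT$. Take a net in $K$ of mesh $c\rho\la^2/\Theta$. Consider the event that the
arc from some net point has $m+2$ such crossings with values in an interval of
length $(m+9)\rho$. Its probability is at most
\[
C(\Theta/\rho\la^2)^m(CT)^{m+2}(CT\rho)^{m+1}=\la^{1-o(1)}<1 .
\]
Hence we can fix $\varphi$ so that
\begin{equation}\label{gp}
\begin{array}{c}
\text{an arc of duration $2T/3$ has at most $m+1$ crossings with $\varphi$}\\
\text{in any given interval of length $(m+7)\rho$ contained in $[1,\infty)$.}
\end{array}
\end{equation}

\emph{Markers.} Put $T'=T/(6m+6)$. For integers $i\ge1/\rho$, let $U_i$ be the set
of $z\in S$ such that:
\begin{itemize}
\item $\varphi(z)>i\rho$;
\item $\varphi<i\rho$ at the crossings at times in $[-T',0)$;
\item $\varphi<(i+m+6)\rho$ at the crossings at times in $[-T',T']$.
\end{itemize}
For a \emph{color} $e\in\{1,\dots,m+6\}$, let $V_e$ be the union of the $U_i$ with
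$i\equiv e \pmod{m+6}$. No orbit goes from $V_e$ to $V_e$ in a time in $(0,T']$.
The second condition excludes this for equal indices, and the third for different
ones. Call $z$ an \emph{$e$-marker} if $\varphi(z)\ge3/2$ and
$B(z,\la^{2m+4})\subset V_e$. Markers lie in $K$, at distance at least $\la/3$
from $E$.

Call $a$ a \emph{peak} if $v=\varphi(a)\ge2$ and $\varphi<v+\rho$ at all crossings
at times in $[-T/3,T/3]$. By \eqref{gp}, at most $m+1$ of these crossings have
$\varphi\ge v-(m+5)\rho$. So some multiple $i\rho\in[v-(m+4)\rho,v-\rho]$ is at
distance at least $\rho/2$ from the values at all of them. Starting from $a$, move
to the preceding crossing with $\varphi>i\rho$, as long as there is one within time
$2T'$. After at most $m$ moves we stop at a point $z$. It satisfies the three
conditions for $U_i$, with margin $\rho/2$ and with $2T'$ in place of $T'$. Hence
$z$ is a marker, and $\varphi(z)\ge v-(m+4)\rho$.

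Now let $f$ and $a$ be as in item 2, so that $\varphi(a)\ge\Psi(a)\ge2$. If $a$ is
not a peak for $g$, its $f$-orbit has within time $T$ a crossing where $\varphi$ is
larger by $\rho/2$. After at most $8/\rho$ such moves we reach a peak. So within
time $\la^{-C}$ the $f$-orbit comes $\Theta\la^{q-1}$-close to a marker $z$ with
$\Psi(z)\ge\Psi(a)-1/T-C\rho$.

\emph{Columns.} Put $r_e=\la^{2m+4+e}$. As centers of color $e$ take a maximal
$r_e$-separated set of $e$-markers, and give them radius $r_e$. Item 2 follows from
the last paragraph. The balls $B(z,40r_e)$ lie in $V_e$ and have bounded overlap.

We choose the intervals among the slots $[6Nl,6Nl+5N]$, $1\le l\le C_1$, one center
at a time and in increasing order of color. Since $N=o(T_-)$, all slots lie in
$[0,T'/4]$, and also in $[0,T'_-/4]$ in the situation of item 3. Thus the tubes are
embedded. Two tubes of one color are disjoint unless their balls meet and their
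slots are equal. This forbids a bounded number of slots.

Consider next an earlier column $(z',r',I')$ of smaller color or of the previous
level. Then $r\le\la r'$. The two tubes are disjoint if, during $I$, the orbit of
$z$ avoids the enlarged tube in which $10r'$ is replaced by $20r'$ and $I'$ is
lengthened by $1$ at each end. A visit to it forces the $g$-orbit of $z$, or its
$g_-$-orbit for the previous level, to cross $B(z',40r')$ at a time of absolute
value less than $T'/2$, respectively $T'_-/2$. There is at most one such crossing
for each color and level, and it lies in boundedly many balls. Each ball forbids at
most three slots. The number of forbidden slots is therefore bounded independently
of $C_1$, and a free slot exists if $C_1$ is large.
\end{proof}

\subsection*{Removing jumps}

The next lemma plays the part of Pugh's linear algebra.

\begin{lemma}\label{l-lin}
Let $A_1,\dots,A_N\in GL(m,\re)$ with $\|A_k^{\pm1}\|\le\Theta$. There are a
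Euclidean norm $\|\cdot\|$ with $\Theta^{-C}|v|\le\|v\|\le\Theta^C|v|$, and
operators $R_k\ge0$ that are self-adjoint for it, such that
\[
\sum_kR_k=I,\qquad\|R_k\|\le\frac mN,\qquad
|A_kR_kv|\le\frac mN\,p_k\|v\|,\quad\text{where }p_k=\min_{\|w\|=1}|A_kw| .
\]
\end{lemma}

\begin{proof}
Minimize $\sum_k\log\|BA_k^{-1}\|^2_{HS}$ over $B\in SL(m,\re)$. Each term is at
least $2\log(\|B\|/\Theta)$. Comparing with $B=I$, we see that the minimum is
attained and that $\|B\|\le C\Theta^2$ there. Put $\|v\|=|Bv|$, and change
coordinates so that $B=I$.

The matrices $Q_k=A_k^{-1}(A_k^{-1})^*/\|A_k^{-1}\|_{HS}^2$ are positive and have
trace one. The first variation says that $\sum Q_k$ is orthogonal to all traceless
symmetric matrices. Hence $\sum Q_k=(N/m)I$. Take $R_k=(m/N)Q_k$. Then
$\|A_kQ_k\|=\|A_k^{-1}\|/\|A_k^{-1}\|_{HS}^2\le1/\|A_k^{-1}\|=p_k$.
\end{proof}

Equip each tower with this norm and with a \emph{gauge}
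$\delta:\re^m\to[0,\infty)$ that is $\kappa$-Lipschitz for it, where
$\kappa=1/(100m)$. Consider a finite list of items. Each item consists of a tower,
an entry $\alpha$, and an exit $\beta$ with $\|\beta-\alpha\|\le\delta(\alpha)$.

A \emph{block} is a run of consecutive items whose first and last items belong to
the same tower. It has the entry of the first and the exit of the last. A
\emph{path} for the block is a sequence $a_0,\dots,a_N$ from its entry to its exit,
with $a_k-a_{k-1}=R_kw_k$ for some vectors $w_k$.

\begin{lemma}\label{l-path}
There is $c_1=c_1(m)>0$ such that the list can be partitioned into blocks having
paths with $\|w_k\|\le6\delta(a_0)$ and $\|a_k-a_0\|\le6m\delta(a_0)$, and such that
the paths of two different blocks of the same tower satisfy
\begin{equation}\label{sep}
\|a_k-a_k'\|\ge c_1\max(\delta(a_0),\delta(a_0'))\qquad(0\le k\le N).
\end{equation}
\end{lemma}

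\begin{proof}
Let the first item have entry $\alpha$. End the first block at the last item of the
same tower whose entry is within $\delta(\alpha)$ of $\alpha$. Continue in the same
way with the remaining items. These blocks satisfy
$\|\beta-\alpha\|\le3\delta(\alpha)$. The entries of two of them in one tower
satisfy $\|\alpha-\alpha'\|\ge\frac12\max(\delta(\alpha),\delta(\alpha'))$.

From now on we only merge blocks, so the entries keep this separation. If
$\|a-\alpha\|\le30m\delta(\alpha)$, then $\delta(a)$ and $\delta(\alpha)$ agree up
to a factor $2$. So for each $a$ at most $C_2=C_2(m)$ entries with
$\delta(\alpha)>0$ satisfy this inequality. Put $\eta=1/(60mC_2)$. Given a
partition, define in each tower
\[
\mu(a)=5\delta(a)-\eta\sum_\alpha\bigl(30m\delta(\alpha)-\|a-\alpha\|\bigr)_+ ,
\]
the sum being over the entries of its blocks. Then $4\delta\le\mu\le5\delta$, and
$\mu$ is $1$-Lipschitz.

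Call a partition with paths \emph{admissible} if $\|w_k\|\le\mu(a_k)$ always holds.
The initial partition with $w_k=\beta-\alpha$ is admissible. An admissible path has
$\|a_k-a_0\|\le5m\max_l\delta(a_l)$. Hence $\max_l\delta(a_l)\le\delta(a_0)/0.95$,
which gives the first two bounds.

Take an admissible partition with as few blocks as possible, and put $c_1=\eta/2$.
Suppose that \eqref{sep} fails at $k$, for a path $a$ and a later path $a'$. Write
$d=\max(\delta(a_0),\delta(a_0'))$ and $v=a_k'-a_k$, so that $\|v\|<c_1d$. Merge the
two blocks together with all blocks between them. Use the controls $w_l+v$ for
$l\le k$ and $w'_l+v$ for $l>k$. With $F_l=R_1+\dots+R_l$, the new path is
\[
\tilde a_l=a_l+F_lv\quad(l\le k),\qquad
\tilde a_l=a'_l-(I-F_l)v\quad(l\ge k).
\]
It goes from $a_0$ to $a'_N$. Since $0\le F_l\le I$, each of its points has moved by
at most $\|v\|$.

The merger only deletes entries, so $\mu$ does not decrease anywhere. One deleted
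entry is $a_0'$. We have $\|a_0-a_0'\|\le13md$, hence $\delta(a_0')\ge0.87d$. We
also have $\|\tilde a_l-a_0'\|\le19md$. So $\mu(\tilde a_l)$ increases by at least
$\eta d\ge2\|v\|$. This pays for the change of control and for the change of
position. The new partition is admissible and has fewer blocks, a contradiction.
\end{proof}

Fix a subfamily of the towers, and let $\|f-g\|_0\le\la^{q-1}$. A \emph{route} is a
finite sequence of $f$-orbit arcs with finitely many passes through these towers.
The first and last arcs may be half-orbits. Consecutive arcs are joined in one of
two ways:
\begin{itemize}
\item by a \emph{jump} from $H_0(\alpha)$ to $H_0(\beta)$, which counts as a pass
with entry $\alpha$ and exit $\beta$;
\item by a \emph{gap}, which is an arbitrary discontinuity.
\end{itemize}
Except at jumps, no arc may begin or end in the middle of a pass. A pass without a
jump has $\beta=\alpha$. Let $h_k(a)$ be the crossing on floor $k$ of the $f$-orbit
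of $H_0(a)$.

\begin{prop}\label{p-real}
Let $0<\sigma\le\la^q$, and consider a route whose jumps occur at deep passes and
satisfy $|\alpha-\beta|\le\la^{q+1}$. Assume that in each tower of the subfamily:
\begin{enumerate}
\item[(a)] $|h_k(a)-h_k(a')-A_k(a-a')|\le\la^{1/3}(|a-a'|+\sigma)$ for
$a,a'\in B(0,6r)$;
\item[(b)] some $r^*\in[4r,5r]$ satisfies
$\bigl||\alpha|-r^*\bigr|\ge\sigma$ for all entries $\alpha$.
\end{enumerate}
Then there is $\xi\in\G$, supported on the floors of these towers, with
\[
\|\xi-\id\|_0\le\la^{q-1}/10,\qquad\|D^2\xi\|\le\frac1{\sigma\la},\qquad
[\xi]\le\frac{C}{N\omega(\sigma\la)},
\]
and a route of $\xi\circ f$ without jumps that has at most $\la^{-C}$ deep passes.
The new route is obtained by partitioning the passes into blocks and replacing each
block by one pass with the same entry and exit. The parts of the route before,
between and after the blocks are unchanged.
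\end{prop}

\begin{proof}
Use the gauge
\[
\delta(a)=\min\bigl(\la^q,\ \kappa\dist_{\|\cdot\|}(a,\re^m\setminus B(0,r^*))\bigr).
\]
It equals $\la^q$ at deep entries. At any entry it is either $0$ or at least
$\sigma\la^{o(1)}$. Apply Lemma~\ref{l-path} to the list of passes. Paths with
$\delta(a_0)=0$ are constant.

For a path with $\delta(a_0)>0$ and $1\le k\le N$, put $y=h_k(a_{k-1})$ and
$v=h_k(a_k)-y$. Since $p_k=\la^{o(1)}$, hypothesis (a) and Lemma~\ref{l-lin} give
$|v|\le Cp_k\delta(a_0)/N$. By (a) and \eqref{sep}, every other path in this tower
satisfies
\[
|h_k(a'_{k-1})-y|\ge\tfrac12c_1p_k\max(\delta(a_0),\delta(a_0')).
\]
So the balls $B(y,b)$, with $b=c_1p_k\delta(a_0)/10$, are disjoint and miss the
points of the constant paths.

On each of these balls let $\xi(x)=x+\chi((x-y)/b)v$, where $\chi$ is now a fixed
bump function with $\chi(0)=1$. Then $\|D\xi-I\|\le C/N$ and
$\|D^2\xi\|\le C/(Nb)$. As $\sigma\la\le b\le\la^{q-o(1)}$, the bounds follow from
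\eqref{interp}.

The $(\xi\circ f)$-orbit of $H_0(a_0)$ visits $h_1(a_1),\dots,h_N(a_N)$ in turn. An
orbit can meet the support of $\xi$ only during a pass, so the other parts of the
route are unchanged. Finally, \eqref{sep} with $k=0$ shows that the deep entries of
the blocks are $\la^{q+1}$-separated, which bounds their number.
\end{proof}

Write $\la_+$ for the value of $\la$ at the next level. We only use the proposition
with $\sigma\ge\la_+^{C}$. Then $\log(1/\sigma\la)\le CT\log^5T$, so \eqref{mod}
gives $\omega(\sigma\la)\ge c\log^6T/T$. Therefore
\begin{equation}\label{cost}
[\xi]\le C/\log^2T .
\end{equation}

\section{Homoclinic classes}\label{s-hc}

This section is devoted to the following result. Here $p_Y$ is the continuation of
$p$.

\begin{thm}\label{t-hom}
Let $p$ be a hyperbolic periodic orbit of $X$. Let $\Sigma$ be a compact set, and
let $U\supset\Sigma$ be an open set whose closure misses $p$ and the singularities.
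Suppose that $C_Y(p_Y)$ meets $\Sigma$ for all $Y$ in a neighborhood $\mathcal U$ of
$X$ in $\XX$. Then some smooth $Y\in\mathcal U$ has an orbit in
$W^u_Y(p_Y)\cap W^s_Y(p_Y)$ that meets $U$.
\end{thm}

We first remove the jumps of a single chain. In the next two lemmas, $(g,E)$ is a
free preparation at level $T$, with periodic orbits $\Gamma$, and we use all the
lower towers of Lemma~\ref{l-tow}. Let $\mathcal D$ be the union of their sets
$H_0(B(0,2r))$, and let $\Lambda$ be the union of $\Gamma$ and the singularities.

\begin{lemma}\label{l-count}
A complete $g$-orbit that misses $\mathcal D$ lies in $\Lambda$. For
$0<\sigma\le\la$, an orbit arc without deep passes has at most
$\la^{-C}\log(1/\sigma)$ core crossings at distance $\ge\sigma$ from $\Gamma$.
\end{lemma}

\begin{proof}
Delete a piece of duration $\la^{-C}$ at each finite end of the arc. By
Lemma~\ref{l-tow}, every remaining crossing with $\Psi\ge2$ is within $2\la$ of
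$\Gamma$.

Suppose that there is a core crossing well inside the remaining arc. Then there is
one in the core part of $S_2$, so the arc comes within $2\la$ of some $O\in\Gamma$.
Let $o$ be a crossing of $O$ in the core part of $S_2$. The arc passes within
$2\Theta\la$ of $o$, where $\Psi\ge2$. By the separation of $\Gamma$, that crossing
is in fact within $2\la$ of $o$. The same reasoning applies at each turn, forwards
and backwards, along the whole remaining arc.

By item 3 of Lemma~\ref{l-ks}, all but $C\la^{-1}\log(\Theta/\sigma)$ turns stay
within $\sigma$ of $O$. This proves the bound. For a complete regular orbit missing
$\mathcal D$, the same argument shows that the orbit is $O$.
\end{proof}

\begin{lemma}\label{l-con}
Let $O\subset\Lambda$ be an orbit and let $z\in M$. In each case below, where
$\dashv$ refers to $X^g$, there is $\zeta\in\G$ supported on the lower towers, with
\[
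\|\zeta-\id\|_0\le\la^{q-1}/10,\qquad\|D^2\zeta\|\le\la^{-C},\qquad
[\zeta]\le C/\log^2T,
\]
such that $\zeta\circ g$ has the stated orbit.
\begin{enumerate}
\item If $O\dashv z$: a negative half-orbit $P\subset W^u(O)$ ending within
$e^{-T}$ of $z$.
\item If $z\dashv O$: a positive half-orbit $P\subset W^s(O)$ starting within
$e^{-T}$ of $z$.
\item If $z\dashv z$: a critical orbit passing within $e^{-T}$ of $z$.
\end{enumerate}
In cases 1 and 2, for every $\sigma\le\la$ the core crossings of $P$ are covered by
$\la^{-C}\log(1/\sigma)$ balls of radius $\sigma$.
\end{lemma}

\begin{proof}
\emph{Moving the jumps to the towers.} We claim that for each $\eta>0$ there is
$\varepsilon>0$ with the following property. If an $\varepsilon$-curve from $a$ to
$b$ meets $\mathcal D$ at most at its ends, then an orbit arc goes from $B(a,\eta)$
to $B(b,\eta)$. Its duration is close to that of the curve, or both exceed $T$. If
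$a\in O$ we may instead take a negative half-orbit in $W^u(O)$, and similarly if
$b\in O$.

To see this, take a sequence of such curves with $\varepsilon\to0$ and with ends
converging to $a$ and $b$. If their durations are bounded, they converge to an orbit
arc. Otherwise the forward orbit of $a$ and the backward orbit of $b$ miss
$\mathcal D$. So does any complete orbit on which the middle parts of the curves
accumulate. By Lemma~\ref{l-count}, the middle parts stay near $\Lambda$. Being
connected, they stay near a single orbit $O'\subset\Lambda$. Hence $a\in W^s(O')$
and $b\in W^u(O')$. As $O'$ is hyperbolic, the inclination lemma \cite{PM} gives
long arcs from points arbitrarily near $a$ to points arbitrarily near $b$. If
$a\in O$ then $O'=O$ and $b\in W^u(O)$. This proves the claim.

In cases 1 and 2, cut an $\varepsilon$-curve at its crossings of $\mathcal D$ and
apply the claim. We get a route with arbitrarily small jumps, all at deep passes,
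whose finite end is as near $z$ as we wish. If that end lies in the middle of a
pass, prolong the route to complete the pass. There are finitely many passes, since
the tubes stay away from $\Lambda$.

In case 3 we may assume $z\notin\Lambda$. The orbit of $z$ then meets $\mathcal D$
at a chain recurrent point. The claim gives a closed route with arbitrarily small
jumps through a point arbitrarily near that one. Only boundedly many jumps occur in
bounded time, so the route also comes as near $z$ as we wish. Cut it open there, or
just before the pass that contains that point.

\emph{Counting passes.} Start with the first deep pass. Merge it with the last deep
pass of the same tower whose entry is within $\la^{q+1}/2$ of its own, deleting what
lies between. Continue with the next deep pass. Now the jumps are at most
$\la^{q+1}$, and there are at most $\la^{-C}$ deep passes.

On an arc between deep passes, all but $CT$ passes are preceded on that arc, within
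time $T$, by a core crossing at distance $\ge\la$ from $\Gamma$. By
Lemma~\ref{l-count}, the total number of passes is at most $\la^{-C}$. So hypothesis
(b) of Proposition~\ref{p-real} holds with $\sigma$ a fixed power of $\la$.
Hypothesis (a) holds for $f=g$, because $r\le\la^7$ and $\|D^2g\|\le\la^{-1}$.

The proposition now gives $\zeta$ and a true orbit. The ends of the route are
unchanged and the tubes are much thinner than $e^{-T}$, so this orbit passes within
$e^{-T}$ of $z$. In case 3 it is periodic. The new passes contain at most $\la^{-C}$
crossings. The other crossings of $P$ lie on the old arcs, so the covering bound
follows from Lemma~\ref{l-count}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-hom}]
Enlarge the core to contain all discs reached from $U$ within time $1$. Choose
$\Psi$ equal to $3$ at the points of $S_2$ whose $X$-orbit comes very near $\Sigma$
within time $1$, and at most $2$ off a small neighborhood of them. Then, for $g$
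close to the identity:
\begin{itemize}
\item every $g$-orbit through $\Sigma$ has a crossing with $\Psi=3$;
\item every $g$-orbit having a crossing with $\Psi>2$ meets $U$.
\end{itemize}
In particular the continuation of $p$, which we still call $p$, has no crossing
with $\Psi>2$.

Take $T_0$ large and $T_{j+1}=T_j^+$. An index $j$ refers to level $T_j$. We shall
build prepared pairs $(g_j,E_j)$ with
\[
g_0=\tau_0,\qquad g_{j+1}=\tau_{j+1}\circ\zeta_j\circ g_j .
\]
Each $\tau_j$ comes from Lemma~\ref{l-ks} or Lemma~\ref{l-cut}. Each $\zeta_j$ is
the identity or comes from Lemma~\ref{l-con}. The hypothesis
$\|D^2(\zeta_j\circ g_j)\|\le e^{T_{j+1}}$ holds at each step. At each level we fix a
system of columns whose tubes avoid those of the previous level.

Later we shall apply one more map $\xi_j$ per level, satisfying \eqref{cost}. Since
$\log T_j\ge\log T_0+j$, all perturbations of levels $\ge i$ together have seminorm
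at most $C/\log T_i$. So by \eqref{norms} all the fields below lie in $\mathcal U$
if $T_0$ is large. Each perturbation of level $j$ has $C^0$ size at most $e^{-T_j}$.

Put $\theta_0=2.7$ and $\theta_j=\theta_{j-1}-5/T_j$, so that $\theta_j>2.5$. An
upper tower of level $j$ is \emph{active} if its center has $\Psi\ge\theta_j$. An
orbit with a pass through an active tower meets $U$. So it is enough to produce a
homoclinic orbit with such a pass.

\medskip
\emph{Step 1: finitely many cells.}
Prepare level $0$ freely and put $\zeta_0=\id$. In each active tower of level $0$,
cover $\cl(B(0,2r))$ by finitely many balls of radius $\la_0^{q+3}$ centered in it.
We call their images under $H_0$ \emph{cells}. If $\Delta$ is a cell, $2\Delta$
denotes the image of the doubled open ball.

We claim that for each $j$ the class $\mathcal C$ of $p$ for $g_j$ meets a cell. By
item 2 of Lemma~\ref{l-tow}, it suffices to find $a\in\mathcal C\cap S$ with
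$\Psi(a)\ge2.8$ and $\dist(a,E_0)\ge\la_0$. The class meets $\Sigma$, so it has a
crossing with $\Psi=3$. If that crossing does not serve, it is within $2\la_0$ of a
crossing $o$ of $\Gamma_0$. Any point of $\mathcal C$ in the annulus
\[
2\la_0<|a-o|\le4\Theta_0\la_0
\]
would serve, by the separation of $\Gamma_0$. Suppose that there is none. Then
$\mathcal C\cap\cl(B(o,2\la_0))$ is invariant under the $g_j$-holonomy once around
the orbit of $o$, and under its inverse. The orbits through this set form an open
and closed part of $\mathcal C$, hence all of $\mathcal C$. Then $p$ has a crossing
with $\Psi>2$, which is false. The claim follows.

\medskip
\emph{Step 2: both invariant manifolds reach one cell.}
Suppose that level $j\ge1$ has been prepared freely. By Step 1, the class of $p$ has
a point $z$ in some cell $\Delta$. Lemma~\ref{l-con} gives $\zeta_j$ and a
half-orbit $P$ with its end in $2\Delta$. If $\Delta$ has not been selected before,
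we take $P\subset W^u(p)$. If it has, we take $P\subset W^s(p)$.

At the following levels put $\zeta_i=\id$, and prepare with Lemma~\ref{l-cut},
protecting $P$. This is allowed because $\la_j^{-C}T_i\le e^{T_i/4}$ for $i>j$. If we
continued in this way forever, the fields would converge in the $C^1$ topology to a
field that still has $P$.

Now consider the property that some point of $2\Delta$ reaches the local unstable,
or stable, manifold of $p$ within a given time. This property is $C^1$ open. So
after finitely many levels it holds for every possible continuation of the
construction. At that point we stop protecting $P$, prepare the next level freely,
and repeat.

There are finitely many cells, so some cell $\Delta$ is eventually selected twice.
After this second half-orbit has been secured, we continue with free preparations
and $\zeta_i=\id$ up to a level $J$. The map $g_J$ has a negative half-orbit
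$P^u\subset W^u(p)$ and a positive half-orbit $P^s\subset W^s(p)$, both with their
ends in $2\Delta$. They reach fixed local manifolds of $p$ in a time bounded
independently of $J$. Hence, for $J$ large, at most $\la_J^{-1}$ passes through
active towers of level $J$ meet them.

\medskip
\emph{Step 3: descent.}
Put $f_J=g_J$. We construct $f_{j-1}=\xi_j\circ f_j$, with $\xi_j$ supported on the
active towers of level $j$. We stop as soon as we obtain a homoclinic orbit with a
pass through an active tower. Until then we keep the following two properties.
\begin{enumerate}
\item[$(\mathrm A_j)$] The map $f_j$ has half-orbits $P^u\subset W^u(p)$ and
$P^s\subset W^s(p)$ whose ends are crossings within $\sum_{i>j}e^{-T_i}$ of
$2\Delta$.
\item[$(\mathrm B_j)$] The entries of the passes through active towers of level $j$
that meet $P^u\cup P^s$ are covered by $\la_{j+1}^{-C}$ balls whose radii have sum
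at most $e^{-T_{j+1}/3}$.
\end{enumerate}
Points count as balls of radius zero, so both hold for $j=J$.

Assume both at level $j$. We check the hypotheses of Proposition~\ref{p-real} for
$f_j$ and the active towers of level $j$. Clearly $\|f_j-g_j\|_0\le\la_j^{q-1}$. The
number $e^{-T_{j+1}/3}$ is far smaller than the radii of these towers. So
$(\mathrm B_j)$ gives hypothesis (b), with $\sigma=\la_{j+1}^{C}$ for a suitable
constant $C$.

For hypothesis (a), consider the crossings along a pass through an upper tower of
level $j$. The map $\zeta_j$ is the identity there, since it acts on lower towers.
So are $\zeta_{j+1}$ and $\xi_{j+1}$, since the tubes of levels $j$ and $j+1$ are
disjoint. All factors of level $\ge j+2$ together have $C^0$ size at most
$4e^{-T_{j+2}}$. Hence $h_k$ differs from the corresponding map for
$\tau_{j+1}\circ g_j$ by at most $4\Theta_je^{-T_{j+2}}\le\la_j\sigma$. The latter
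map has derivative within $\la_j$ of $A_k$, because
\[
\|\tau_{j+1}-\id\|_{C^1}\le e^{-T_{j+1}},\qquad
\|D^2g_j\|\le\la_j^{-1},\qquad r\le\la_j^7 .
\]
This proves (a).

Let $j\ge1$. Prolong $P^u$ and $P^s$, if necessary, to complete their terminal
passes. Apply the proposition to the route formed by $P^u$, a gap, and $P^s$. This
defines $\xi_j$. If the gap lies inside a block, the new route is a homoclinic orbit
with a pass through an active tower, and we are done.

Otherwise we get two new half-orbits with at most $\la_j^{-C}$ deep passes through
active towers of level $j$. They have crossings within $e^{-T_j}$ of the old ends.
Cutting them there gives $(\mathrm A_{j-1})$.

To prove $(\mathrm B_{j-1})$, take a pass through an active tower of level $j-1$ that
meets the new half-orbits. At most $T_{j-1}$ units of time earlier, its orbit has a
crossing $a$ with $\Psi(a)\ge\theta_{j-1}-1/T_j$. There are two cases.
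\begin{itemize}
\item Suppose $\dist(a,E_j)\ge\la_j$. Apply item 2 of Lemma~\ref{l-tow} at level $j$
to $f_{j-1}$. It shows that $a$ is within time $\la_j^{-C}$ of a deep pass through
an active tower of level $j$. So our pass is within time $\la_j^{-C}$ of one of the
deep passes just counted, or of one of the two ends. There are at most $\la_j^{-C}$
such passes.
\item Otherwise $a$ lies in one of the balls of \eqref{thin} at level $j$. In time
$T_{j-1}$ such a ball has at most $CT_{j-1}$ images under holonomy. In the
coordinates of the towers, its radius is multiplied by at most
$\Theta_{j-1}^2=e^{o(T_j)}$. So these entries are covered by $\la_j^{-2}$ balls whose
radii have sum at most $e^{-T_j/3}$.
\end{itemize}
This proves $(\mathrm B_{j-1})$. The constants do not grow during the descent,
because the bound on deep passes in Proposition~\ref{p-real} does not depend on the
route.

\medskip
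\emph{Step 4: the last connection.}
Suppose that we reach $j=0$. By $(\mathrm A_0)$, the end of $P^u$ is $H_0(\alpha)$ and
the start of $P^s$ is $H_0(\beta)$ in one active tower, with $|\alpha|<3r$ and
$|\alpha-\beta|\le\la_0^{q+1}$. Join them by a jump. Hypotheses (a) and (b) were
checked in Step 3. So Proposition~\ref{p-real} gives a homoclinic orbit of
$\xi_0\circ f_0$ with a pass through an active tower.

Only finitely many smooth maps have been composed, so the resulting field is smooth.
\end{proof}

\section{Proof of Theorem \ref{thA} and Corollary \ref{cor}}\label{s-pr}

\begin{proof}[Proof of Theorem~\ref{thA}]
Smooth Kupka--Smale fields are $C^\infty$ dense \cite{PM}, hence dense in $\XX$. So
for each $k$, the fields whose critical orbits of period at most $k$ are hyperbolic
form an open dense set. Locally on it, these orbits are given by finitely many
continuations. By separability, it suffices to treat one continuation $Y\mapsto O_Y$
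on one open set $\mathcal V$.

Fix a countable family of pairs of concentric small balls $B\Subset B'$, such that
each point belongs to $B$ for pairs with $B'$ arbitrarily small. For each pair
consider three alternatives, the first only when $O_Y$ is periodic:
\begin{enumerate}
\item $H_Y(O_Y)$ meets $B'$, or $C_Y(O_Y)$ misses $\cl(B)$.
\item A hyperbolic critical orbit of $Y$ meets $B'$, or $\CR(Y)$ misses $\cl(B)$.
\item $W^u_Y(O_Y)$ meets $B'$, or no $z\in\cl(B)$ satisfies $O_Y\dashv z$.
\end{enumerate}
Each defines a $C^1$ open set. We show that each is dense, in $\mathcal V$ for the
first and third and in $\XX$ for the second. Suppose that one of them fails on an
open set $\mathcal U$. Choose a smooth $X\in\mathcal U$ with hyperbolic
singularities.

Suppose it is the first. Choose a sphere $\Sigma$ between $B$ and $B'$ that contains
no singularity, and a thin neighborhood $U\Subset B'$ of $\Sigma$. For
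$Y\in\mathcal U$ the orbit $O_Y$ misses $B'$, while the connected set $C_Y(O_Y)$
meets $\cl(B)$. So $C_Y(O_Y)$ meets $\Sigma$. Theorem~\ref{t-hom} gives a smooth
field in $\mathcal U$ with a homoclinic orbit through $B'$. A $C^\infty$ small
perturbation makes this orbit transverse, a contradiction.

Suppose it is the second or the third. Make a free preparation $g$ of the identity
at a large level. Then $X^g\in\mathcal U$. So some $z\in\cl(B)$ satisfies
$z\dashv z$, or $O\dashv z$ respectively, where $O\subset\Lambda$ is the continuation.
Lemma~\ref{l-con} gives a smooth field in $\mathcal U$ with a critical orbit, or
with $W^u(O)$, meeting $B'$. In the former case a $C^\infty$ small perturbation
makes the orbit hyperbolic. Both conclusions are contradictions.

Thus a generic $X$ satisfies all the alternatives for all pairs, and so does $-X$.
This gives
\[
C_X(p)\subset H_X(p),\qquad\CR(X)\subset\cl(\cri(X)),\qquad
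\{y:O\dashv y\}\subset\cl(W^u_X(O)).
\]
The opposite inclusions always hold, and $\Omega(X)$ lies between $\cl(\cri(X))$ and
$\CR(X)$. Finally, suppose that $O\dashv x$, $x_k\to x$, $t_k\ge0$ and
$X_{t_k}(x_k)\to y$. Then $O\dashv y$. This is the Lyapunov stability of
$\{y:O\dashv y\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Each homoclinic class $H$ is a chain recurrence class. A transitive set lies in a
single such class, which gives item 1. A point of $W^s(H)\cap W^u(H)$ is chain
equivalent to $H$, and so is every point on a cycle through $H$. This gives items 2
and 6.

Since the chain relation is closed, a chain recurrence class with a point close
enough to $H$ lies in any prescribed neighborhood of $H$. This gives item 3. It also
shows that an isolated $H$ is open in $\Omega(X)$. Conversely, let $H$ be
$\Omega$-isolated. An orbit that stays near $H$ has both limit sets in $H$, so it
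lies in $H$ by item 2. This proves item 4.

Let $H$ be hyperbolic. A periodic orbit with a point near $H$ stays near $H$. So it
has local invariant manifolds of uniform size, which cross those of a nearby point
of $H$. Hence it is chain equivalent to $H$ and lies in $H$. By item 2 of
Theorem~\ref{thA}, $H$ is $\Omega$-isolated, and item 5 follows from item 4.

If there are finitely many homoclinic classes, then $\Omega(X)$ is their union
together with finitely many singularities. So their union is closed, and each is
$\Omega$-isolated, hence isolated. Conversely, isolated classes are disjoint and
open in $\Omega(X)$. If their union is compact, they are finite in number.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{l-sec}]
We use Liao's scaled flow boxes (see \cite{GY}). Near a regular point $y$, divide
lengths by $|X(y)|$. The resulting field has norm one at $y$, and on a ball of fixed
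radius its derivatives are bounded independently of $y$. So it has uniformly smooth
flow boxes of a fixed size.

Fix a small $t_0$. Let $D(y,\epsilon)$ be the normal disc at $y$ of radius
$\epsilon|X(y)|$, where $\epsilon\ll t_0$. Choose a maximal family of points $y_i$ for
which the boxes $X_{[-t_0,t_0]}(D(y_i,\epsilon))$ are disjoint. It is locally finite
in the regular set, by volume. The box of any regular point meets one of these
boxes. So its orbit meets some $D(y_i,C\epsilon)$ within time $3t_0$. Put
$\ell_i=C\epsilon|X(y_i)|$.

By volume again, each box $X_{[-2t_0,2t_0]}(D(y_i,8C\epsilon))$ meets at most $k$
others, with $k$ independent of $\epsilon$. In the time coordinate of this box, a
flow translate of a neighboring disc occupies an interval of length $O(\epsilon)$.
So for small $\epsilon$ we can choose $t_i\in[0,t_0]$ successively, in such a way
that $X_{t_i}(D(y_i,8C\epsilon))$ is at time distance at least $t_0/(4k)$ from the
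earlier neighboring discs. Take $D_i=X_{t_i}(D(y_i,7C\epsilon))$ and
$s_0=t_0/(10k)$.
\end{proof}

We use the Lov\'asz local lemma \cite{EL} in the following form. Consider finitely
many events, each determined by some of a family of independent random variables.
Suppose that each has probability at most $\pi$ and shares variables with at most
$D$ others, where $4\pi(D+1)\le1$. Then with positive probability none of them
occurs.

\begin{proof}[Proof of Lemma~\ref{l-ks}]
Put $\gamma=\Theta^{-A}$, where $A=A(m)$ is large, and
$\Xi=\Theta^{m+10}\gamma^{-m}$. A matrix is \emph{$\gamma$-hyperbolic} if no
eigenvalue has modulus in $[e^{-\gamma},e^\gamma]$. Suppose that
$\|L^{\pm1}\|\le\Theta$, that $1/2\le|z|\le2$, and that $\log|z|$ is at distance at
least $\gamma/2$ from the logarithms of the moduli of the eigenvalues of $L$.
Cramer's rule gives
\begin{equation}\label{res}
\|(z-L)^{-1}\|\le C\,\Xi\,\Theta^{-10}.
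\end{equation}
In particular, a perturbation of size $C\Theta/\Xi$ takes a $3\gamma$-hyperbolic
matrix to a $2\gamma$-hyperbolic one, and a $2\gamma$-hyperbolic matrix to a
$\gamma$-hyperbolic one.

Call a periodic orbit \emph{$r$-good} if its period is at most $4T$, its Poincar\'e
map has $\gamma$-hyperbolic derivative, and its crossings are $r$-separated. We use
the following fact.

\medskip\noindent
$(*)$ \emph{Suppose $\|D^2g\|\le1/r$. Let $a$ be within $r/\Xi$ of a crossing $o$ of
an $r$-good orbit, and let $a'$ be a crossing of the orbit of $a$ at a time in
$(0,4T]$. Then $|a-o|\le\Xi|a-a'|$.}
\medskip

Indeed, $a'$ is within $\Theta r/\Xi$ of a crossing $o'$ of the good orbit. If
$o'\ne o$, then $|a-a'|\ge r/2$. If $o'=o$, the holonomy $a\mapsto a'$ fixes $o$. Its
derivative is $\gamma$-hyperbolic at $o$ and varies by at most $C\Theta/\Xi$ between
$o$ and $a$. So \eqref{res} with $z=1$ applies.

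\medskip
\emph{The induction.} In this proof only, $g_k$ and $r_k$ denote the following
objects. Put $t_k=(3/2)^ks_0/2$ and $r_k=\Theta^{-1}\Xi^{-6k}$. Let $K_k$ be the
closure of the core part of $S_{4+1/(k+1)}$. We construct maps $g_k$ with
$\|D^2g_k\|\le1/r_k$, and sets $\Gamma_k$ of $r_k$-good orbits, such that:

\medskip\noindent
$(\mathrm P_k)$ \emph{If $a\in K_k$ has a return $a'$ in time at most $t_k$ with
$|a-a'|\le r_k$, then $\dist(a,\Gamma_k)\le\Xi|a-a'|$.}
\medskip

For $k=0$ take $g_0=g$ and $\Gamma_0=\emptyset$, since there are no such returns.
Assume $(\mathrm P_k)$, with $t_k<T$. Put $d=r_k/\Xi^2$ and $b=r_k/\Xi^4$. Let
$(a_i)$ be a maximal $b$-separated subset of
$\{a\in K_{k+1}:\dist(a,\Gamma_k)>d\}$. Take standard bump functions $\chi_i$, equal
to $1$ on $B(a_i,2b)$ and supported in $B(a_i,3b)$. Set
\[
g_{k+1}=(\id+u_k)\circ g_k,\qquad
u_k(a)=\sum_i\chi_i(a)\bigl(v_i+B_i(a-a_i)\bigr).
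\]
The vectors $v_i$ and the matrices $B_i$ are independent, and uniform in balls of
radii $\Theta^{-6}b$ and $\Theta^{-6}$. Then
\[
\|u_k\|_0\le b/2,\qquad\|Du_k\|\le C\Theta^{-6},\qquad
\|D^2g_{k+1}\|\le C/b\le1/r_{k+1}.
\]
Nothing changes within $d/2$ of $\Gamma_k$.

Let $a\in K_{k+1}$ have a $g_{k+1}$-return $a'$ in time at most $t_{k+1}$, with
$|a-a'|\le r_{k+1}$. Suppose first that $\dist(a,\Gamma_k)\le d$. The $g_k$-orbit of
$a$ returns within $2\Theta b$, so $(*)$ gives $\dist(a,\Gamma_k)\le2\Xi\Theta b$.
Hence the whole arc stays within $d/2$ of $\Gamma_k$, and it is the same for $g_k$
and $g_{k+1}$. A second use of $(*)$ gives $\dist(a,\Gamma_k)\le\Xi|a-a'|$.

Otherwise $a\in B(a_i,b)$ for some $i$. Whatever the parameters are, no
$g_{k+1}$-orbit goes from $B(a_i,\Theta^2b)$ back to that ball in time at most
$0.9t_k$. Otherwise $(\mathrm P_k)$ would put $a_i$ within $C\Xi\Theta^2b<d$ of
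$\Gamma_k$. Therefore
\begin{equation}\label{once}
\text{an orbit starting in $B(a_i,\Theta^2b)$ returns to it at most once in time
$1.6t_k$.}
\end{equation}
Let $\mathcal E_i$ be the event that, for some such $a\in B(a_i,b)$, the holonomy
$F:a\mapsto a'$ has a derivative that is not $2\gamma$-hyperbolic.

\medskip
\emph{The probability of $\mathcal E_i$.} Take a net of mesh $r_{k+1}$ in $B(a_i,b)$,
with at most $C(b/r_{k+1})^m$ points. If $\mathcal E_i$ occurs, some net point
$\bar a$ satisfies $|F(\bar a)-\bar a|\le3\Theta r_{k+1}$, and $DF(\bar a)$ is not
$3\gamma$-hyperbolic.

By \eqref{once} we have $F=(\id+u_k)\circ h$ near $\bar a$, where $h$ gives the first
arrival in $B(a_i,3b)$ before $\id+u_k$ is applied. The point $h(\bar a)$ and the
matrix $Dh(\bar a)$ do not depend on $(v_i,B_i)$, and $h(\bar a)\in B(a_i,2b)$.
Condition on all the other parameters.
\begin{itemize}
\item Given $B_i$, the condition on $F(\bar a)$ confines $v_i$ to a ball of radius
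$3\Theta r_{k+1}$. This has probability at most $(3\Theta^7r_{k+1}/b)^m$.
\item The matrix $L=I+Du_k(h(\bar a))$ does not depend on $v_i$. It is bounded and
has density at most $C\Theta^{6m^2}$. The set of $L$ for which $L\,Dh(\bar a)$ is
not $3\gamma$-hyperbolic meets each ray in at most $m$ intervals of logarithmic
length $6\gamma$. So this condition has probability at most $C\gamma\Theta^{6m^2}$.
\end{itemize}
Summing over the net, $\mathcal E_i$ has probability at most
$C\gamma\Theta^{6m^2+7m}$.

The event $\mathcal E_i$ depends only on the bumps within $C\Theta b$ of the
crossings of the $g_k$-orbit of $a_i$ up to time $2t_k$. There are at most
$CT\Theta^m$ of them. Following orbits backwards, we see that each bump is involved
in at most $CT\Theta^{2m}$ events. For $A$ large, the local lemma gives parameters
for which no $\mathcal E_i$ occurs.

For these parameters and $a$ as above, the derivative of $F$ varies by at most
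$C\Theta/\Xi$ on $B(a,\Xi r_{k+1})$. By \eqref{res} and the contraction principle,
$F$ has a fixed point within $\Xi|a-a'|$ of $a$, with $\gamma$-hyperbolic derivative.
The crossings of its orbit are $b$-separated. Otherwise we could transport two close
crossings to the fixed point and contradict \eqref{once}. So this orbit is
$r_{k+1}$-good. Adding all such orbits to $\Gamma_k$ gives $\Gamma_{k+1}$ and
$(\mathrm P_{k+1})$.

\medskip
\emph{Conclusion.} Stop at the first $k$ with $t_k\ge T$. Then $k=O(\log T)$, so
$r_k=\la^{o(1)}$. The composition $\tau$ of the maps $\id+u_l$ has the required
bounds. Put $\Gamma=\Gamma_k$. By $(*)$, crossings of different good orbits are at
least $r_k/\Xi$ apart. This gives item 1 and the finiteness of $\Gamma$. Item 2
follows from $(\mathrm P_k)$.

For item 3, let $L$ be the derivative of the Poincar\'e map at $o$. By \eqref{res}
and Cauchy's formula on the circles $|z|=e^{\pm\gamma/2}$, the equation
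$x_{j+1}-Lx_j=e_j$ has a Green function with $\|G_j\|\le\Xi e^{-\gamma|j|/2}$. Put
$x_j=a_j-o$ for $0\le j\le l$, and $x_j=0$ otherwise. Then
$|e_j|\le\la^{1-o(1)}|x_j|$, except for $j=-1$ and $j=l$, where
$|e_j|\le2\Theta\la$. Let
\[
Z=\max_{0\le j\le l}\frac{|x_j|}{e^{-\gamma j/4}+e^{-\gamma(l-j)/4}} .
\]
Convolution with $G$ gives $Z\le C\Xi\Theta\la+C\Xi\gamma^{-1}\la^{1-o(1)}Z$. Hence
$Z\le1$, and item 3 follows because $\gamma/4\ge\la$.
\end{proof}

\end{document}
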